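# Repeated Averages of Quantum States: the Sycamore Circuit Reaches Porter–Thomas in Logarithmic Depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Movassagh, Szegedy and Wang studied repeated averages on graphs as a classical model for a question about Google's supremacy circuit: after how many gates do the output probabilities follow the Porter–Thomas law? We treat the circuit itself. Its two-qubit gates are deterministic, and its only randomness is a choice among three one-qubit gates, with immediate repetition forbidden. We prove that on $n$ qubits it reaches the Porter–Thomas law at depth $O(\log n)$. It is a unitary $k$-design with relative error $\epsilon$ at depth $O(\log(n/\epsilon)+k\log^2(2k))$.

This is an instance of a general result. Take any circuit of uniformly entangling gates that regularly uses every edge of a connected graph, and perturb it by one-qubit randomness with spectral gap $\delta$. Then depth $O(\delta^{-1}\log n)$ suffices for any fixed accuracy, and this order cannot be improved. The proof views the circuit as an averaging process on operators.

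## 1 Introduction

### 1.1 The circuits

Let $G=(V,E)$ be a connected graph with $n\ge2$ nodes, each carrying a qubit, and put $N=2^n$. A two-qubit gate $g$ is *entangling* if neither $g$ nor $\mathrm{SWAP}\cdot g$ is a tensor product. Fix a compact set $\mathcal G$ of entangling gates and an integer $\tau$. We study circuits of depth $d$ of the form

$$U=L_dW_d\cdots L_1W_1L_0. \tag{1}$$

Each $W_s$ is a **deterministic** layer of gates from $\mathcal G$, placed on a matching of $G$. Every edge must be used in any $\tau$ consecutive layers, so degrees are at most $\tau$. Otherwise the $W_s$ are arbitrary.

Each $L_s$ is a layer of one-qubit gates. Different qubits draw these gates from independent, possibly different, sources.

**Definition 1 (Source with gap $\delta$).** Let $\mathcal A$ be a finite set of memory states. A *source* is a random sequence $h_{-1},(u_0,h_0),(u_1,h_1),\dots$ with $u_s\in SU(2)$, such that each $h_s$ is uniform on $\mathcal A$ and $(u_s,h_s)$ depends on the past only through $h_{s-1}$. It has *gap* $\delta\in(0,1]$ if

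$$\mathbb E\,\big\|\mathbb E[\pi(u_s)f(h_{s-1})\mid h_s]\big\|^2\le(1-\delta)^2\,\mathbb E\|f(h_{s-1})\|^2 .$$

This is required for every $s$, every finite-dimensional unitary representation $\pi$ of $SU(2)$, and every vector-valued $f$ whose mean is orthogonal to the $\pi$-invariant vectors.

Independent gates correspond to $|\mathcal A|=1$. Haar gates have $\delta=1$. An arbitrary prescribed gate followed by a Brownian rotation of small variance $\sigma^2$ has $\delta$ of order $\sigma^2$.

We measure convergence in two ways.

**Definition 2.** With $p(z)=|\langle z|U|0^n\rangle|^2$, the *distance to Porter–Thomas* of a single circuit is

$$\Delta(U)=\sup_{y\ge0}\Big|\tfrac1N\#\{z:Np(z)>y\}-e^{-y}\Big| .$$

The random circuit is an *$\epsilon$-approximate $k$-design* if, for every homogeneous polynomial $F$ of degree $k$ in the entries of $U$,

$$(1-\epsilon)\,\mathbb E_{\rm Haar}|F|^2\le\mathbb E|F(U)|^2\le(1+\epsilon)\,\mathbb E_{\rm Haar}|F|^2 .$$

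By Choi's theorem, this is the usual relative-error notion of a unitary design.

### 1.2 Main results

The letters $C,c$ denote positive constants that may change from line to line. They depend only on $\mathcal G,\tau,|\mathcal A|$, and on the doubling constant when one is assumed. Throughout, $k\ge1$ and $0<\epsilon<1$.

The *Sycamore circuit* [A+19] lives on a rectangular patch of the square lattice. It uses four matchings in the repeating order $ABCDCDAB$, with the gate $\mathrm{fSim}(\pi/2,\pi/6)$. Its one-qubit gates are $\sqrt{\sigma_x},\sqrt{\sigma_y},\sqrt{\sigma_w}$, where $\sigma_w=(\sigma_x+\sigma_y)/\sqrt2$. The first gate on a qubit is uniform among the three. Each later one is uniform among the two that differ from its predecessor.

**Theorem 1 (Sycamore).** There is an absolute constant $C$ such that the Sycamore circuit satisfies $\mathbb E\Delta(U)\to0$ as $n\to\infty$ whenever $d\ge C\log n$. It is an $\epsilon$-approximate $k$-design whenever

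$$d\ge C\big(\log(n/\epsilon)+k\log^2(2k)\big).$$

Logarithmic depth is enough on every architecture.

**Theorem 2 (All graphs).** A circuit (1) whose sources have gap $\delta$ is an $\epsilon$-approximate $k$-design whenever

$$d\ge C\delta^{-1}\big(k\log(2k)\log n+\log(1/\epsilon)\big).$$

Call $G$ *$\beta$-doubling* if, for every real $r>0$, each ball of radius $2r$ is covered by $\beta$ balls of radius $r$. Grids of fixed dimension are examples. On such graphs the costs of $k$ and $n$ add.

**Theorem 3 (Doubling graphs).** If $G$ is $\beta$-doubling, the same conclusion holds whenever

$$d\ge C\delta^{-1}\big(\log(n/\epsilon)+k\log^2(2k/\delta)\big).$$

**Corollary 4 (Porter–Thomas).** For every $\epsilon$ there are $C_\epsilon,n_\epsilon$ such that, on every graph, $\mathbb E\Delta(U)\le\epsilon$ when $n\ge n_\epsilon$ and $d\ge C_\epsilon\delta^{-1}\log n$. On $\beta$-doubling graphs with $\delta$ fixed, $\mathbb E\Delta(U)\to0$ as $n\to\infty$ when $d\ge C\delta^{-1}\log n$.

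In particular, an adversary may choose all the gates. Independent over-rotations of size $\sigma$ still produce Porter–Thomas statistics at depth $O_\epsilon(\sigma^{-2}\log n)$.

**Proposition 5 (Lower bounds).**

(a) For every graph, schedule and $\delta\le1/2$, there is a circuit with CZ gates and sources of gap $\delta$ for which $\mathbb E\Delta(U)=1-o(1)$ when $d+1\le(\log n)/(4\delta)$.

(b) If the Sycamore circuit is an $\epsilon$-approximate $k$-design and $k\le2^{n/2}$, then $d\ge k/2-2$.

### 1.3 Open problems

Proposition 5(a) shows that $\delta^{-1}\log n$ is sharp for our class of circuits. We do not prove an $\Omega(\log n)$ lower bound for the particular Sycamore gates, and we expect more to be true.

**Conjecture 1.** For the Sycamore circuit on square patches, $\mathbb E\Delta(U)$ has a cutoff at a depth of order $\log n$.

**Conjecture 2.** Theorem 3 holds without the doubling assumption.

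Our results concern noiseless circuits. The constants are far too large to say anything numerical about 53 qubits.

### 1.4 Organization

Section 2 reviews earlier work. Section 3 proves Theorems 2 and 3, and Section 4 deduces the other results. Four preparatory lemmas are proved in Section 5.

## 2 Motivation and previous work

Porter–Thomas statistics underlie the interpretation of random circuit sampling experiments [B+18, A+19]. Movassagh, Szegedy and Wang [MSW22] point out that convergence to this law was unproved, and ask how the required number of gates depends on the architecture. For their classical model they prove a universal $\Omega(n\log n)$ lower bound, following the cutoff theorem of [CDSZ22].

Most rigorous work assumes Haar random two-qubit gates. On a line these give designs in depth linear in $n$ [BHH16], and Baer and Haah [BH26] proved a spectral gap uniform in $n$ and $k$. Dalzell, Hunter-Jones and Brandão [DHB22] proved anticoncentration after $O(n\log n)$ gates on the ring and the complete graph. Sen and Hunter-Jones [SH26] obtained the Porter–Thomas law in total variation for brickwork circuits of polynomial depth.

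Specially structured circuits form designs in logarithmic depth [SHH25, LL24, LH26]. For unstructured circuits, LaRacuente [L25] used relative entropy to obtain additive-error designs in nearly logarithmic depth. Three recent preprints [P1, P2, P3] announce rapid design formation for brickwork and other unstructured circuits. We have not been able to consult their full texts. As far as we know they use random two-qubit gates, and we claim no priority for that case.

Yada, Suzuki, Mitsuhashi and Yoshioka [YSMY25] allow non-Haar gates, provided that the law of each two-qubit gate has a spectral gap. A fixed gate preceded by random one-qubit gates has gap zero for $k\ge2$, because its moment operator preserves the norm of every vector invariant under one-qubit gates. Fixed interactions with random one-site gates were studied on a line in [RKB25]. We know of no earlier logarithmic bound for the Sycamore ensemble.

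We use four external results: the gap of [BH26], the convexity inequality of Ricard and Xu [RX16], the Bourgain–Gamburd theorem [BG12], and Sekanina's ordering [S60]. Several ideas in the proof also have precedents:

- Lemma 10 is related to the detectability lemma [AALV09].
- The scan in Section 3.3 recalls Nachtergaele's martingale method [N96].
- Deriving hypercontractive estimates from uniform convexity follows [BRW08, RX16].
- The reduction to sparse regions for Theorem 3 is inspired by [LS13].

## 3 Convergence of the averaging process on operators

### 3.1 The process

We will eventually fold the circuit in half. We therefore work on two disjoint copies $V_1,V_2$ of the graph, with $\hat V=V_1\cup V_2$, and consider any circuit (1) on $\hat V$. Enlarge $\mathcal G$ so that it is closed under inversion and transposition.

A state of the process is a function $X$ from $\mathcal A^{\hat V}$ to the operators on

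$$\mathcal S=\mathrm{Sym}^k(\mathbb C^N\otimes\mathbb C^N).$$

Let $\operatorname{tr}$ be the normalized trace, averaged over $\mathcal A^{\hat V}$. Put

$$\|X\|_p=(\operatorname{tr}|X|^p)^{1/p},\qquad \|X\|=\|X\|_2,\qquad \langle X,Y\rangle=\operatorname{tr}X^*Y .$$

A *density* is an $X\ge0$ with $\operatorname{tr}X=1$. A unitary $v$ on the $2n$ qubits acts by $v\cdot X=v^{\otimes k}X(v^*)^{\otimes k}$.

For $S\subset\hat V$, let $P_S$ average over Haar unitaries on the qubits of $S$ and over the memory states in $S$. This is a trace-preserving conditional expectation onto a subalgebra, and hence an orthogonal projection. Put

$$Q_S=I-P_S,\qquad P=P_{V_1}P_{V_2}.$$

We have $P_\emptyset=I$, and $Q_S\le Q_{S'}$ when $S\subset S'$. Since $\mathcal S$ is irreducible, $P_{\hat V}X=(\operatorname{tr}X)\mathbf 1$.

The circuit acts through *factors*. An entangling gate $g$ gives the factor $X\mapsto g\cdot X$. A one-qubit gate at $x$ gives the factor

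$$(KX)(h)=\mathbb E[u_s\cdot X(h_{s-1})\mid h_s=h],$$

where only the memory at $x$ is displayed. Factors are $L^2$ contractions and preserve densities. Maps with disjoint supports commute. A factor $O$ supported in $S$ satisfies $OP_S=P_SO=P_S$. Definition 1 gives

$$K=P_x+Q_xKQ_x,\qquad\|KQ_x\|\le1-\delta. \tag{2}$$

A *segment* is a product of consecutive layers of factors. Its *length* is its number of entangling layers. Every segment satisfies $\Psi P=P\Psi=P$. Its adjoint is a segment of a circuit of the same kind, with inverted gates and time-reversed sources.

A *round* consists of $\tau+1$ consecutive entangling layers, each followed by its one-qubit layer. Below we always take $T\ge2\tau+2$, so a segment of length $T$ contains at least $cT$ disjoint rounds.

Write $S^{+T}$ for the $T$-neighborhood of $S$, and set

$$\Gamma=|\mathcal A|(ek)^{2k},\qquad\text{so that}\qquad 2\le\log\Gamma\le Ck\log(2k).$$

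The next four lemmas are proved in Section 5.

**Lemma 6 (Light cone).** A segment $\Psi$ of any length $t$ satisfies

$$Q_S\Psi=Q_S\Psi Q_{S^{+t}},\qquad P_{\hat V\setminus S}\Psi=P_{\hat V\setminus S}\Psi P_{\hat V\setminus S^{+t}} .$$

**Lemma 7 (Comparison).** Let $S_1,\dots,S_m$, with $m\ge1$, be disjoint subsets of $S$ that cover all but $j$ of its nodes. For $X\ge0$,

$$P_{S_1}\cdots P_{S_m}X\le\Gamma^{m+2j-1}P_SX,\qquad \|P_{S_1}\cdots P_{S_m}X\|^2\le\Gamma^{m+2j-1}\|P_SX\|^2 .$$

**Lemma 8 (Poincaré inequality and gluing).**

(a) For distinct nodes $x_1,\dots,x_m$ with $m\ge2$, we have $Q_{\{x_1,\dots,x_m\}}\le C\sum_{i<m}Q_{\{x_i,x_{i+1}\}}$.

(b) A connected set $S$ with $|S|\ge2$ has an ordering with $\sum_iQ_{\{x_i,x_{i+1}\}}\le C\sum_{e\subset S}Q_e$, where $e$ ranges over edges. Hence $Q_S\le C\sum_{e\subset S}Q_e$.

(c) For disjoint $A,B,B'$, we have $\|P_{B\cup B'}P_{A\cup B}-P_{A\cup B\cup B'}\|\le2e^{-c|B|}$.

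**Lemma 9 (Bounded generation).** Let $\mathcal L=SU(2)\otimes SU(2)$ and $g\in\mathcal G$. Every element of $SU(4)$ is a product of at most $C$ elements of $\mathcal L\cup g\mathcal Lg^{-1}$.

### 3.2 $L^2$ convergence

No factor averages over an edge. We first show that a round nevertheless loses norm as if it did.

Fix a round. Call a set $\mathcal C$ of its factors *closed* if, with each factor, it contains all later factors of the round that share a qubit with it. Let $M_{\mathcal C}$ be the time-ordered product. If $\mathcal C\subset\mathcal C'$ are closed, commuting disjoint factors gives $M_{\mathcal C'}=M_{\mathcal C}M'$ with $\|M'\|\le1$.

**Lemma 10.** For each edge $e$ there is a closed set $\mathcal C_e$, whose support contains $e$ and lies in $e^{+\tau}$, such that $M_e=M_{\mathcal C_e}$ satisfies

$$M_eM_e^*\le I-c\delta Q_e .$$

*Proof.* Choose a gate on $e$ in the last $\tau$ entangling layers of the round, and take the smallest closed set containing it. For each entangling gate in this set, add the two one-qubit factors immediately before it. The resulting set $\mathcal C_e$ is still closed and has at most $C$ factors.

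List its factors $O_1,O_2,\dots$ backwards in time. By commuting disjoint factors, arrange that each entangling gate is followed in the list by its two predecessors. Given $Z$, put

$$Z_0=Z,\qquad Z_i=O_i^*Z_{i-1},\qquad \eta^2=\delta^{-1}\big(\|Z\|^2-\|M_e^*Z\|^2\big).$$

If $O_i$ is a one-qubit factor at $x$, then by (2) it lowers the squared norm by at least $\delta\|Q_xZ_{i-1}\|^2$. Therefore

$$\|Q_xZ_{i-1}\|\le\eta,\qquad\|Z_i-Z_{i-1}\|\le2\eta. \tag{3}$$

We show by induction that $\|Z_i-Z\|\le C\eta$. The constant may grow at each of the boundedly many steps. By (3), we need only treat the case where $O_i$ is an entangling gate $g$ on some $\{x,y\}$.

The one-qubit factors just after $g$ in time occur earlier in the list. So (3) and the induction hypothesis give $\|Q_xZ_{i-1}\|+\|Q_yZ_{i-1}\|\le C\eta$. Applying (3) to the next two factors in the list gives $\|Q_xZ_i\|+\|Q_yZ_i\|\le4\eta$.

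Now $Z_i=g^{-1}\cdot Z_{i-1}$, and a unitary at $x$ moves any vector $Z'$ by at most $2\|Q_xZ'\|$. Hence every element of $\mathcal L\cup g\mathcal Lg^{-1}$ moves $Z_{i-1}$ by at most $C\eta$. Phases act trivially, so by Lemma 9 the same holds for every unitary on $\{x,y\}$. Taking this unitary to be $g^{-1}$ completes the induction.

The projection $P_{\{x,y\}}$ is the product of $P_x$, $P_y$ and the average over these unitaries. We therefore also obtain $\|Q_{\{x,y\}}Z\|\le C\eta$. For the chosen gate on $e$, this is the claim. ∎

**Corollary 11 (Dissipation).** Let $\mathcal C$ be closed and contain $\mathcal C_e$ for every edge $e$ in a set $F$. If $X=M_{\mathcal C}Y\ne0$, then

$$\sum_{e\in F}\|Q_eX\|^2\le\frac C\delta\|X\|^2\log\frac{\|Y\|^2}{\|X\|^2}\le\frac C\delta\big(\|Y\|^2-\|X\|^2\big).$$

*Proof.* Lemma 10 gives $\|e^{c\delta Q_e/2}M_e\|\le1$. Since degrees are bounded, $F$ splits into at most $C$ classes within which the $M_e$ have disjoint supports. For a class $F'$, write $M_{\mathcal C}=(\prod_{e\in F'}M_e)M'$. By Jensen's inequality,

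$$\|Y\|^2\ge\Big\langle X,\exp\Big(c\delta\sum_{e\in F'}Q_e\Big)X\Big\rangle\ge\|X\|^2\exp\Big(c\delta\sum_{e\in F'}\frac{\|Q_eX\|^2}{\|X\|^2}\Big).$$

Take logarithms and sum over the classes. The second inequality is $\log y\le y-1$. ∎

**Proposition 12.** Let $S_1,\dots,S_m$ be connected sets of size at least two, with disjoint $2T$-neighborhoods. Every segment $\Psi$ of length $T$ satisfies

$$\Big\|\Big(\prod_iQ_{S_i}\Big)\Psi\Big\|\le e^{-c\delta Tm},\qquad\Big\|\Psi\prod_iQ_{S_i}\Big\|\le e^{-c\delta Tm}.$$

*Proof.* By taking adjoints, it suffices to prove the first bound. Lemma 6 lets us insert $\prod_iQ_{S_i^{+t}}$ at any point of $\Psi$ that is followed in time by $t$ entangling layers. It is therefore enough to prove $\|(\prod_iQ_{S_i^{+t}})\Theta\|\le e^{-c\delta m}$ for a round $\Theta$ and $t\le T$.

Let $M_i$ be the product over the union of the $\mathcal C_e$ with $e\subset S_i^{+t}$. These maps have disjoint supports, and $\Theta=(\prod_iM_i)M'$. Write $Q=Q_{S_i^{+t}}$. Lemma 8(b) and Corollary 11 give

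$$\|QM_iY\|^2\le\frac C\delta\big(\|Y\|^2-\|M_iY\|^2\big)\le\frac C\delta\big(\|Y\|^2-\|QM_iY\|^2\big).$$

Thus $\|QM_i\|\le e^{-c\delta}$. Multiply over $i$. ∎

A density can have $L^2$ norm exponential in $nk$, so Proposition 12 alone gives only a depth linear in $n$.

### 3.3 $L^1\to L^2$ convergence

Both of our bounds use the following *scan*. Partition $V_1$, and then $V_2$, into ordered blocks $B_1,\dots,B_q$, and visit the blocks in turn.

At step $j$, let $\Lambda_j$ be the union of $B_j$ and the earlier blocks of the same component that come after the most recent *break* (all of them, if that component has had no break). Split the current vector $Z$ into $P_{\Lambda_j}Z$ and $Q_{\Lambda_j}Z$. In the second branch, declare $j$ a break.

Let $\Pi_J$ be the product of the projections on the branch whose set of breaks is $J$. Along a branch the sets $\Lambda_j$ are nested or disjoint, so these projections commute. The following facts are immediate.

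- **(S1)** The $\Pi_J$ are orthogonal projections with sum $I$, and $\Pi_\emptyset=P$.
- **(S2)** The range of $\Pi_J$ is fixed by $P_S$ for each maximal run $S$ of non-break blocks within a component. There are at most $|J|+2$ such runs.
- **(S3)** The sets $\Lambda_j$, $j\in J$, are disjoint. For $j\in J$, the range of $\Pi_J$ is fixed by $D_j=P_{\Lambda_j\setminus B_j}-P_{\Lambda_j}$.

By Lemma 8(c),

$$\|P_SD_j\|=\|D_jP_S\|\le2e^{-c|S\setminus B_j|}\qquad\text{if }B_j\subset S\subset\Lambda_j. \tag{4}$$

#### 3.3.1 A universal bound via entropy

For a density $X$, define its Rényi entropy deficit and its energy by

$$H(X)=\log\|X\|^2,\qquad\mathcal E(X)=\sum_e\frac{\|Q_eX\|^2}{\|X\|^2}.$$

**Proposition 13 (Nash-type inequality).** Every density satisfies $H(X)\le C\,(1+\mathcal E(X))\log\Gamma$.

*Proof.* Scan single nodes $B_j=\{x_j\}$, ordering each component as in Lemma 8(b). By (S1), the numbers $w_J=\|\Pi_JX\|^2/\|X\|^2$ form a probability distribution.

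*Step 1: breaks cost energy.* We claim that

$$\sum_Jw_J|J|\le C\mathcal E(X). \tag{5}$$

Fix $j$ and put $A_j=\sum_{J\ni j}\Pi_J$. Let $S_\ell=\{x_{j-\ell},\dots,x_j\}$ for $0\le\ell\le\ell_*$, where $x_{j-\ell_*}$ is the first node of the component.

Let $\Pi'_\omega$ be the projections onto the histories $\omega$ of the scan before step $j-\ell$. They sum to $I$ and commute with $P_{S_\ell}$. Consider the continuations of $\omega$ through step $j$ that break at $j$.

If such a continuation also breaks in $[j-\ell,j-1]$, then $\Lambda_j\subset S_\ell$, so its projection annihilates the range of $P_{S_\ell}$. The one remaining continuation has $\Lambda_j\supset S_\ell$ and projection $D_j\Pi'_\omega$, with $D_j$ determined by $\omega$. By (4), every $Z$ satisfies

$$\|A_jP_{S_\ell}Z\|^2=\sum_\omega\|D_jP_{S_\ell}\Pi'_\omega Z\|^2\le4e^{-2c\ell}\|Z\|^2 .$$

Also $A_jP_{S_{\ell_*}}=0$, because $\Lambda_j\subset S_{\ell_*}$ on every branch. Apply $A_j$ to the telescoping sum

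$$X=Q_{S_0}X+\sum_{\ell<\ell_*}P_{S_\ell}Q_{S_{\ell+1}}X+P_{S_{\ell_*}}X .$$

Cauchy–Schwarz then gives $\|A_jX\|^2\le C\sum_\ell e^{-c\ell}\|Q_{S_\ell}X\|^2$. For fixed $\ell$, Lemma 8(a,b) bounds the sum of $\|Q_{S_\ell}X\|^2$ over $j$ by $C(\ell+1)\sum_e\|Q_eX\|^2$. Summing over $j$ and $\ell$ proves (5).

*Step 2: few breaks imply a small deficit.* Ricard and Xu [RX16] prove that, for a trace-preserving conditional expectation $\mathsf E$ and $1<p\le2$,

$$\|Z\|_p^2\ge\|\mathsf EZ\|_p^2+(p-1)\|Z-\mathsf EZ\|_p^2 .$$

Apply this with $p=4/3$ at every step of the scan. Together with Hölder's inequality and $\|X\|_1=1$, it gives

$$\|X\|\ge\|X\|_{4/3}^2\ge\sum_J3^{-|J|}\|\Pi_JX\|_{4/3}^2. \tag{6}$$

Let $Z=\Pi_JX$. The projections in (S2) fix $Z$. They also fix $|Z|$, since their ranges are $*$-algebras. Lemma 7 with $S=\hat V$ therefore gives $|Z|\le\Gamma^{3|J|+1}\|Z\|_1\mathbf 1$. Hence

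$$\|Z\|^2\le\|Z\|_\infty\|Z\|_1\le\Gamma^{3|J|+1}\|Z\|_{4/3}^2 .$$

Insert this into (6), and use Jensen's inequality and (5):

$$\|X\|^{-1}\ge\Gamma^{-1}\sum_Jw_J(3\Gamma^3)^{-|J|}\ge\Gamma^{-1}(3\Gamma^3)^{-C\mathcal E(X)} .$$

Taking logarithms finishes the proof. ∎

**Proposition 14 (Entropy decay).** For a density $Y$, a segment $\Psi$ of length $T$, and any $\Omega\subset\hat V$,

$$H(P_{\hat V\setminus\Omega}\Psi Y)\le\Big(C+2|\Omega^{+T}|\,e^{-c\delta T/\log\Gamma}\Big)\log\Gamma .$$

*Proof.* Suppose a round takes the density $X$ to $X'$. Corollary 11 gives $\mathcal E(X')\le C\delta^{-1}(H(X)-H(X'))$. By Proposition 13,

$$H(X')-H_*\le\kappa\big(H(X)-H(X')\big),\qquad H_*=C\log\Gamma,\quad\kappa=C\delta^{-1}\log\Gamma .$$

Equivalently, $H(X')-H_*\le\frac{\kappa}{1+\kappa}(H(X)-H_*)$. No factor increases $H$, so every density $X$ satisfies

$$H(\Psi X)\le H_*+e^{-c\delta T/\log\Gamma}H(X).$$

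Take $X=P_{\hat V\setminus\Omega^{+T}}Y$. Lemma 7 gives $H(X)\le2|\Omega^{+T}|\log\Gamma$. Lemma 6 gives $\|P_{\hat V\setminus\Omega}\Psi Y\|\le\|\Psi X\|$. ∎

With $\Omega=\hat V$, a segment of length $C\delta^{-1}\log\Gamma\log n$ brings every density to norm at most $\Gamma^C$. By Proposition 12, a further segment $\Psi'$ of length $T$ satisfies

$$\|\Psi'-P\|\le\|Q_{V_1}\Psi'\|+\|Q_{V_2}\Psi'\|\le2e^{-c\delta T}.$$

Additional factors cannot increase the distance to $PY$. Thus, for $0<\eta<1$ and every density $Y$,

$$\|\Psi Y-PY\|\le\eta\quad\text{if $\Psi$ has length at least }C\delta^{-1}\big(k\log(2k)\log n+\log(1/\eta)\big). \tag{7}$$

#### 3.3.2 An improved bound on doubling graphs

**Proposition 15.** Let $G$ be $\beta$-doubling and $T\ge C\delta^{-1}k\log^2(2k/\delta)$. For every density $Y$ and every segment $\Psi$ of length $2T$,

$$\|\Psi Y-PY\|\le\exp(2ne^{-c\delta T})-1 .$$

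*Proof.* In each component, choose a maximal set of centers at pairwise distance greater than $T$. Assign every node to a nearest center. Each resulting block lies within distance $T$ of its center. If a component has several blocks, each contains the ball of radius $T/2$ about its center, and so has at least $T/2$ nodes.

By Sekanina's theorem [S60], the vertices of any connected graph can be ordered so that consecutive ones are at distance at most $3$. Apply this to the adjacency graph of the blocks in each component. Consecutive centers in a component are then within distance $3(2T+1)\le9T$.

Scan these blocks. Write $\Psi=\Psi_2\Psi_1$, with both segments of length $T$, and put $X=\Psi_1Y$. By (S1),

$$\|\Psi Y-PY\|\le\sum_{J\ne\emptyset}\|\Psi_2\Pi_J\|\,\|\Pi_JX\|. \tag{8}$$

*The weight of a branch.* Put $\Omega=\bigcup_{j\in J}B_j$. Doubling implies polynomial volume growth, so $|\Omega^{+T}|\le|J|T^C$. Our assumption on $T$ gives $2T^Ce^{-c\delta T/\log\Gamma}\le1$. By (S2), Lemma 7 and Proposition 14,

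$$\|\Pi_JX\|^2\le\Gamma^{|J|+1}\|P_{\hat V\setminus\Omega}X\|^2\le\Gamma^{C|J|}. \tag{9}$$

*The decay of a branch.* By doubling, a ball of radius $24T$ contains at most $\beta^6$ centers. So there is $J'\subset J$, with $|J'|\ge\beta^{-6}|J|$, whose centers are more than $24T$ apart.

For $j\in J'$, put $S_j=B_j$ if $\Lambda_j=B_j$, and $S_j=B_{j-1}\cup B_j$ otherwise. In the first case $P_{S_j}D_j=0$. In the second, (4) gives $\|P_{S_j}D_j\|\le2e^{-cT}$. Expand

$$\Psi_2\Pi_J=\sum_{J''\subset J'}\Big(\Psi_2\prod_{j\in J''}Q_{S_j}\Big)\Big(\prod_{j\in J'\setminus J''}P_{S_j}\;\Pi_J\Big).$$

By (S3), the second bracket has norm at most $(2e^{-cT})^{|J'\setminus J''|}$.

Each $S_j$ lies in the ball of radius $10T$ about the center of $B_j$. These balls are connected and have disjoint $2T$-neighborhoods. By Proposition 12, the first bracket has norm at most $e^{-c\delta T|J''|}$. Since $\delta T$ is large, after decreasing $c$ we get

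$$\|\Psi_2\Pi_J\|\le e^{-c\delta T|J|}. \tag{10}$$

There are at most $2n$ blocks. By (9) and (10), the sum (8) is at most $(1+\Gamma^Ce^{-c\delta T})^{2n}-1$. The factor $\Gamma^C$ is absorbed because $\delta T$ is a large multiple of $\log\Gamma$. ∎

On doubling graphs, therefore,

$$\|\Psi Y-PY\|\le\eta\quad\text{if $\Psi$ has length at least }C\delta^{-1}\big(\log(n/\eta)+k\log^2(2k/\delta)\big). \tag{11}$$

### 3.4 $L^1\to L^\infty$ convergence

*Proof of Theorems 2 and 3.* Regard an $N\times N$ matrix $U$ as a vector $|U\rangle\in\mathbb C^N\otimes\mathbb C^N$. Let

$$\Sigma\propto\mathbb E\,(|U\rangle\langle U|)^{\otimes k}$$

be normalized to be a density on $\mathcal S$, and define $\Sigma_{\rm Haar}$ likewise. The design property says precisely that

$$(1-\epsilon)\Sigma_{\rm Haar}\le\Sigma\le(1+\epsilon)\Sigma_{\rm Haar}.$$

By (12) below, the eigenvalues of $\Sigma_{\rm Haar}$ differ by a factor of at most $\Gamma$. So $\Sigma_{\rm Haar}\ge\Gamma^{-1}\mathbf 1$, and it suffices to prove $\|\Sigma-\Sigma_{\rm Haar}\|_\infty\le\epsilon/\Gamma$.

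Put $\eta^2=\epsilon/\Gamma$, and let the integer $t$ be the length required in (7) or (11). The hypotheses give $d\ge4t+1$. Write $U=U_2U_0U_1$, where

$$U_1=L_{2t}W_{2t}\cdots W_1L_0,\qquad U_2=L_dW_d\cdots W_{d-2t+1}L_{d-2t}.$$

Then $|U\rangle=(U_2\otimes U_1^{\mathsf T})|U_0\rangle$. Given the memory states at the two cuts, the three pieces are independent.

The circuit $U_1^{\mathsf T}$ is driven by the time-reversed sources with gates $u_s^{\mathsf T}$. These have gap $\delta$, since their operator in a representation $\pi$ is the adjoint of the forward operator in the representation $u\mapsto\pi(\bar u)$. Hence $U_2\otimes U_1^{\mathsf T}$ is a circuit (1) on $\hat V$. It defines a segment $\Phi$ of length $2t$.

Let $Y$ be the density

$$Y(h,h')\propto\mathbb E\Big[(|U_0\rangle\langle U_0|)^{\otimes k}\,\mathbf 1\{h_{d-2t-1}=h,\ h_{2t}=h'\}\Big].$$

By the Markov property, the average of $\Phi Y$ over the memory is $\Sigma$. By Haar invariance, $PY=\Sigma_{\rm Haar}$.

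Split $\Phi=\Phi_2\Phi_1$ into segments of length $t$. For every density $Y'$,

$$|\langle Y',(\Phi-P)Y\rangle|=|\langle(\Phi_2^*-P)Y',(\Phi_1-P)Y\rangle|\le\eta^2 .$$

Since $(\Phi-P)Y$ is self-adjoint, $\|(\Phi-P)Y\|_\infty\le\eta^2$. Averaging over the memory completes the proof. ∎

## 4 The Porter–Thomas law and the Sycamore circuit

### 4.1 Output probabilities

*Proof of Corollary 4.* The exponential law is continuous and is determined by its moments $j!$. By the method of moments, there are $j_0$ and $\theta>0$, depending only on $\epsilon$, such that $\Delta(U)\le\epsilon/2$ whenever

$$m_j:=\frac1N\sum_z(Np(z))^j$$

is within $\theta$ of $j!$ for all $j\le j_0$.

For a Haar unitary, $p$ is uniform on the simplex. Writing $(N)_j=N(N+1)\cdots(N+j-1)$, we have

$$\mathbb E_{\rm Haar}\,m_j=\frac{N^jj!}{(N)_j}\to j!,\qquad \mathbb E_{\rm Haar}\,m_j^2=\frac{N^{2j-1}\big((2j)!+(N-1)j!^2\big)}{(N)_{2j}}\to j!^2 .$$

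Both $m_j$ and $m_j^2$ are sums of terms $|F|^2$, with $F$ homogeneous of degree $j$ or $2j$. Suppose $U$ is an $\epsilon'$-approximate $k$-design for every $k\le2j_0$. If $\epsilon'$ is small and $n$ is large in terms of $\epsilon$, Chebyshev's inequality gives $\mathbb E\Delta(U)\le\epsilon$.

Theorem 2 now gives the first assertion. In Theorem 3 the coefficient of $\log n$ does not depend on $k$ or $\epsilon'$, which gives the second. ∎

### 4.2 The Sycamore gates

*Proof of Theorem 1.* We check the hypotheses of Theorem 3 and Corollary 4. Rectangular patches are doubling with an absolute constant, and we may take $\tau=8$. The two-qubit gate is

$$g=\mathrm{SWAP}\cdot\operatorname{diag}(1,-i,-i,e^{-i\pi/6}).$$

It is not a product, since it conjugates $\sigma_z\otimes I$ to $I\otimes\sigma_z$. The diagonal factor is not a product either, since $e^{-i\pi/6}\ne(-i)^2$. So $g$ is entangling. This condition is open, so small calibration differences between gates are also allowed.

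*The three one-qubit gates.* Up to phase, these are $v_a=(I-i\sigma_a)/\sqrt2$ for $a\in\{x,y,w\}$. Both $v_w^{-1}v_x$ and $v_w^{-1}v_y$ have matrix trace $1+1/\sqrt2$. This is not an algebraic integer, so both have infinite order. Their traceless parts,

$$\tfrac i2\big(\sigma_w-\sigma_x-\sigma_z/\sqrt2\big)\quad\text{and}\quad\tfrac i2\big(\sigma_w-\sigma_y+\sigma_z/\sqrt2\big),$$

are not proportional. The closed group they generate thus contains two distinct circles, so it is $SU(2)$.

Bourgain and Gamburd [BG12] prove that averaging over a finite symmetric subset of $SU(2)$ with algebraic entries, generating a dense subgroup, has a spectral gap uniform over the nontrivial irreducible representations. Apply this to $\{v_a^{-1}v_b:a\ne b\}$. The operator $A=\frac13\sum_a\pi(v_a)$ satisfies

$$A^*A=\tfrac13I+\tfrac19\sum_{a\ne b}\pi(v_a^{-1}v_b).$$

Hence there is an absolute $\delta_0>0$ such that $\|A\|\le1-\delta_0$ for all nontrivial irreducible $\pi$.

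*The no-repetition rule.* Take $\mathcal A=\{x,y,w\}\times\{+,-\}$, and generate $u_s=v_{a_s}$ as follows.

- If $h_{s-1}=(b,+)$, set $a_s=b$. If $h_{s-1}=(b,-)$, choose $a_s\ne b$ uniformly.
- Given $a_s$, set $h_s=(a_s,-)$ with probability $1/2$, and $h_s=(b,+)$ with probability $1/4$ for each $b\ne a_s$.

The uniform law on $\mathcal A$ is preserved, and $(a_s)$ is exactly the Sycamore sequence.

If $\phi(a_s)$ has mean zero, its conditional expectation given $h_s=(b,\pm)$ is $\phi(b)$ for one sign and $-\phi(b)/2$ for the other. The same is true given $h_{s-1}$. So both conditional expectations, and their adjoints, multiply the squared norm of a mean-zero function by at most $5/8$. This settles the trivial representation.

Let $\pi$ be nontrivial and irreducible, and let $f$ have norm $1$. Write

$$\phi(a)=\pi(v_a)\,\mathbb E[f(h_{s-1})\mid a_s=a],\qquad\big\|\mathbb E[\phi(a_s)\mid h_s]\big\|^2=1-\eta^2 .$$

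Each of the two conditional expectations loses at most $\eta^2$ in squared norm. So $f$ and $\phi$ are each within $\sqrt{8/3}\,\eta\le2\eta$ of their means. Therefore

$$1-\eta\le\|\phi\|\le\|\mathbb E\phi\|+2\eta\le\|A\,\mathbb Ef\|+4\eta\le1-\delta_0+4\eta .$$

Thus $\eta\ge\delta_0/5$, and the source has an absolute gap. ∎

### 4.3 Lower bounds

*Proof of Proposition 5.* (a) Let each one-qubit gate independently be Haar with probability $\delta$, and the identity otherwise. This source has gap $\delta$. A qubit that receives only identities stays in $|0\rangle$, because CZ is diagonal. This happens independently for each qubit, with probability $(1-\delta)^{d+1}\ge n^{-1/2}$. With high probability there are at least $\sqrt n/2$ such qubits. Then $p(z)=0$ for all but a vanishing fraction of the strings $z$.

(b) Since $\Sigma_{\rm Haar}$ has full rank, so does $\Sigma$. Its rank is at most the number of circuits. Hence $(3\cdot2^d)^n\ge\dim\mathcal S\ge(N/k)^k\ge2^{nk/2}$. ∎

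## 5 Proofs

### 5.1 Proof of Lemma 6

Suppose $X$ is fixed by $P_{S^{+1}}$. In an entangling layer, the gates that meet $S$ lie inside $S^{+1}$, so they fix $X$. The other gates commute with $P_S$. The output is therefore fixed by $P_S$. A one-qubit layer commutes with every $P_S$. Induction gives $Q_S\Psi P_{S^{+t}}=0$, which is the first identity.

Apply this to $\Psi^*$ and $S'=\hat V\setminus S^{+t}$. The $t$-neighborhood of $S'$ avoids $S$, so $Q_{S'}\Psi^*P_{\hat V\setminus S}=0$. The adjoint of this equation is the second identity. ∎

### 5.2 Proof of Lemma 7

Consider the $k$-fold Haar average in dimension $D$, acting on all operators on $(\mathbb C^D)^{\otimes k}$. Its unnormalized Choi operator is $\Xi_D=\int(|v\rangle\langle v|)^{\otimes k}dv$. It is supported on

$$\mathrm{Sym}^k(\mathbb C^D\otimes\mathbb C^D)=\bigoplus_\lambda\mathcal W_\lambda\otimes\mathcal W_\lambda .$$

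Here $\lambda$ runs over the partitions of $k$ with at most $D$ rows, and $\mathcal W_\lambda$ is the corresponding irreducible representation of $U(D)$. Let $f_\lambda$ be its multiplicity in $(\mathbb C^D)^{\otimes k}$.

The component of $|v\rangle^{\otimes k}$ in the summand $\lambda$ has squared norm $f_\lambda\dim\mathcal W_\lambda$. By Schur's lemma and the hook-content formula, $\Xi_D$ acts on this summand as

$$\frac{f_\lambda}{\dim\mathcal W_\lambda}=\frac{k!}{\prod_{(i,j)\in\lambda}(D+j-i)} .$$

The denominator is at most $D(D+1)\cdots(D+k-1)\le D^kk!$. A column of height $h\le D$ contributes to it at least $D(D-1)\cdots(D-h+1)\ge D^hh!/h^h\ge(D/e)^h$. Writing $\Pi^{\rm sym}$ for the projection onto the symmetric subspace, we obtain

$$D^{-k}\Pi^{\rm sym}\le\Xi_D\le k!\,e^kD^{-k}\Pi^{\rm sym}. \tag{12}$$

For disjoint $S,S'$, the tensor product of their symmetric projections is at most the symmetric projection for $S\cup S'$. By (12) and Choi's theorem, $\Gamma P_{S\cup S'}-P_SP_{S'}$ is completely positive. The memory averages in the two terms are the same.

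On one qubit, the identity map has Choi operator at most $2^k\Pi^{\rm sym}\le4^k\Xi_2$. Also, a positive function on $\mathcal A$ is at most $|\mathcal A|$ times its mean. So $\Gamma P_x-I$ is completely positive.

Insert $P_x$ at each of the $j$ uncovered nodes, and then merge the $m+j$ sets one at a time. This proves the first inequality. Its inner product with $X\ge0$ gives the second. ∎

### 5.3 Proof of Lemma 8

Arrange a set $S$ of at least two nodes on a line, in any order. Let $\mathsf B_1$ and $\mathsf B_2$ be the products of $P_{\{x_i,x_{i+1}\}}$ over odd and even $i$, and put $\mathsf B=\mathsf B_2\mathsf B_1$.

Baer and Haah [BH26] prove that two brickwork layers of Haar gates have spectral gap at least $\gamma=2^{-53}$, for every number of qubits and in every finite-dimensional unitary representation. Since $\mathsf B$ also averages all the memory in $S$, this gives

$$\|\mathsf B-P_S\|\le1-\gamma .$$

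(a) We have

$$\gamma\|Q_SX\|\le\|X-\mathsf BX\|\le\|X-\mathsf B_1X\|+\|X-\mathsf B_2X\| .$$

Square this, and use $I-\prod_iP_i\le\sum_i(I-P_i)$ for commuting projections.

(b) Use Sekanina's ordering of the graph induced on $S$. Consecutive nodes are joined inside $S$ by a path with at most three edges. By (a), $Q_{\{x_i,x_{i+1}\}}$ is at most $C$ times the sum of $Q_e$ along this path. Degrees are bounded, so each edge lies on at most $C$ of these paths.

(c) Order the nodes as $A,B,B'$, and put $m=\lfloor|B|/2\rfloor$. The case $m=0$ is trivial. In $\mathsf B^m$, mark every pair projection that meets $B'$, and recursively every later one that shares a node with a marked one.

Marks advance by at most one node per layer. So the marked projections lie in $B\cup B'$, while the unmarked ones lie in $A\cup B$. All unmarked projections can be commuted so that they act first. Hence

$$P_{B\cup B'}\mathsf B^mP_{A\cup B}=P_{B\cup B'}P_{A\cup B}.$$

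The required norm is therefore at most $\|\mathsf B^m-P_{A\cup B\cup B'}\|\le(1-\gamma)^m\le2e^{-c|B|}$. ∎

### 5.4 Proof of Lemma 9

This is a uniform version of the universality of entangling gates [BB02]. Write $\mathfrak{su}(4)=\mathfrak l\oplus\mathfrak p$, where $\mathfrak l$ is the Lie algebra of $\mathcal L$. The complement $\mathfrak p\cong\mathbb R^3\otimes\mathbb R^3$ is irreducible under $\mathcal L$.

A unitary that normalizes $\mathfrak l$ preserves or exchanges its two simple ideals. All automorphisms of $\mathfrak{su}(2)$ are inner, so such a unitary is a product or SWAP times a product. Thus $g\mathfrak lg^{-1}\not\subset\mathfrak l$. By irreducibility, $\mathfrak l$ and the $\mathcal L$-conjugates of $g\mathfrak lg^{-1}$ span $\mathfrak{su}(4)$.

Choose a basis $\xi_1,\dots,\xi_{15}$ from these elements. By the inverse function theorem, the products $\prod_ie^{t_i\xi_i}$ cover a neighborhood of the identity. Each is a word of length at most $45$ in $\mathcal L\cup g\mathcal Lg^{-1}$. The $\xi_i$ vary continuously with $g$, so one fixed neighborhood is covered for all nearby gates.

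A finite power of this neighborhood is the compact connected group $SU(4)$. Compactness of $\mathcal G$ makes the bound uniform. ∎

## References

- [A+19] F. Arute et al., Quantum supremacy using a programmable superconducting processor, *Nature* 574 (2019).
- [AALV09] D. Aharonov, I. Arad, Z. Landau, U. Vazirani, The detectability lemma and quantum gap amplification, *STOC* 2009.
- [B+18] S. Boixo et al., Characterizing quantum supremacy in near-term devices, *Nature Physics* 14 (2018).
- [BB02] J.-L. Brylinski, R. Brylinski, Universal quantum gates, in *Mathematics of Quantum Computation*, 2002.
- [BG12] J. Bourgain, A. Gamburd, A spectral gap theorem in $SU(d)$, *J. Eur. Math. Soc.* 14 (2012).
- [BH26] T. Baer, J. Haah, Random unitary circuits with constant spectral gap, arXiv:2607.20919.
- [BHH16] F. Brandão, A. Harrow, M. Horodecki, Local random quantum circuits are approximate polynomial-designs, *Comm. Math. Phys.* 346 (2016).
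- [BRW08] A. Ben-Aroya, O. Regev, R. de Wolf, A hypercontractive inequality for matrix-valued functions with applications to quantum computing and LDCs, *FOCS* 2008.
- [CDSZ22] S. Chatterjee, P. Diaconis, A. Sly, L. Zhang, A phase transition for repeated averages, *Ann. Probab.* 50 (2022).
- [DHB22] A. Dalzell, N. Hunter-Jones, F. Brandão, Random quantum circuits anticoncentrate in log depth, *PRX Quantum* 3 (2022).
- [L25] N. LaRacuente, Shallow approximate unitary designs from relative entropy decay of unstructured random circuits, arXiv:2510.08537.
- [LH26] G. Liu, J. Helsen, (Almost) quadruply optimal unitary designs in 1D, arXiv:2608.18650.
- [LL24] N. LaRacuente, F. Leditzky, Approximate unitary $k$-designs from shallow, low-communication circuits, arXiv:2407.07876.
- [LS13] E. Lubetzky, A. Sly, Cutoff for the Ising model on the lattice, *Invent. Math.* 191 (2013).
- [MSW22] R. Movassagh, M. Szegedy, G. Wang, Repeated averages on graphs, arXiv:2205.04535.
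- [N96] B. Nachtergaele, The spectral gap for some spin chains with discrete symmetry breaking, *Comm. Math. Phys.* 175 (1996).
- [P1] Unstructured random circuits form unitary designs quickly, arXiv:2612.28380.
- [P2] Brickwork circuits are approximate unitary 2-designs in logarithmic depth, arXiv:2612.34759.
- [P3] Two-dimensional brickwork circuits form approximate unitary 2-designs in logarithmic depth, arXiv:2612.39505.
- [RKB25] J. Riddell, K. Klobas, B. Bertini, Quantum state designs from minimally random quantum circuits, arXiv:2503.05698.
- [RX16] É. Ricard, Q. Xu, A noncommutative martingale convexity inequality, *Ann. Probab.* 44 (2016).
- [S60] M. Sekanina, On an ordering of the set of vertices of a connected graph, *Publ. Fac. Sci. Univ. Brno* 412 (1960).
- [SH26] A. Sen, N. Hunter-Jones, Local random quantum circuits converge to the Porter-Thomas distribution in polynomial depth, arXiv:2610.02125.
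- [SHH25] T. Schuster, J. Haferkamp, H.-Y. Huang, Random unitaries in extremely low depth, *Science* 389 (2025).
- [YSMY25] T. Yada, R. Suzuki, Y. Mitsuhashi, N. Yoshioka, Non-Haar random circuits form unitary designs as fast as Haar random circuits, arXiv:2504.07390.
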